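# Viscous heating and blow-up in arbitrarily short time for the full system of compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations of a heat-conducting monatomic ideal gas. In the critical Besov spaces, the Cauchy problem is known to be locally well-posed for $1<p<3$ and to have a discontinuous solution map for $p\ge3$. We prove that for $p>3$ regularity itself fails. Every smooth datum, including a uniform gas at rest at zero temperature, can be made to implode at a prescribed point in an arbitrarily short time. Only the velocity is changed, by an amount that is arbitrarily small in $L^2\cap\dot B^{-1+3/p}_{p,1}$. The same holds in $L^2\cap\dot B^0_{3,q}$ for $q>2$.

## 1. Introduction

The motion of a viscous, heat-conducting monatomic ideal gas in $\mathbb R^3$ is governed by

$$
\begin{cases}
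\partial_t\rho+\operatorname{div}(\rho u)=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla(\rho\theta)=\mathcal Lu,\\
\frac32\rho(\partial_t\theta+u\cdot\nabla\theta)+\rho\theta\operatorname{div}u=\kappa\Delta\theta+\Phi(\nabla u).
\end{cases}\tag{cNS}
$$

Here $\rho,u,\theta$ are the density, velocity and temperature, and

$$\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div},\qquad \Phi(\nabla u)=2\mu|D(u)|^2+\lambda(\operatorname{div}u)^2,$$

where $D(u)$ is the symmetric part of $\nabla u$. The constants satisfy $\mu>0$, $2\mu+3\lambda\ge0$ and $\kappa>0$.

We call $(\rho_0,u_0,\theta_0)$ a *smooth datum* if it differs from a constant state at rest by an element of $H^\infty=\bigcap_kH^k$, and if $\inf\rho_0>0$ and $\theta_0\ge0$. Such a datum has a unique maximal smooth solution.

**Definition** (Besov spaces). For a homogeneous Littlewood–Paley decomposition $\{\phi_j\}_{j\in\mathbb Z}$, set
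$$\|f\|_{\dot B^s_{p,q}}=\big\|\{2^{js}\|\phi_j*f\|_{L^p}\}_j\big\|_{\ell^q}.$$

The system is invariant under $(\rho,u,\theta)\mapsto(\rho,\alpha u,\alpha^2\theta)(\alpha^2t,\alpha x)$. The corresponding critical spaces are $\dot B^{3/p}_{p,q}\times\dot B^{-1+3/p}_{p,q}\times\dot B^{-2+3/p}_{p,q}$.

**A. Well-posedness and ill-posedness.** For $q=1$ and $1<p<3$, local well-posedness is due to Danchin [8] and Chikami–Danchin [6]. Chen–Miao–Zhang [5] proved norm inflation for $p>3$. Aoki–Iwabuchi [1] reached $p=3$, using data whose only perturbed component is the velocity. Iwabuchi–Ogawa [12] treated two dimensions.

These ill-posedness results make a norm of the temperature large, but they produce no singularity. They leave open whether the defect lies in the norm or in the flow. For related systems, small oscillating velocities are harmless. They give global solutions of the incompressible equations (Koch–Tataru [14]). They also give global solutions of the barotropic equations for $2\le p<6$, under a low-frequency condition (Guo–Song–Yang [11]).

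**B. Implosion.** Merle–Raphaël–Rodnianski–Szeftel [16] constructed barotropic flows whose density becomes infinite in finite time. Further profiles and non-radial solutions were obtained in [2,4], and the monatomic case in [20]. Gu–Huang [10] recently proved implosion for the full system. In these works the data are large and are prepared close to the imploding profile.

Our result shows that the ill-posedness of the full system is caused by actual singularities, and that these occur near every smooth datum.

**Theorem 1.1.** *Let $3<p\le\infty$ and $1\le q\le\infty$, or let $p=3$ and $2<q\le\infty$. Let $(\rho_0,u_0,\theta_0)$ be a smooth datum, $x_0\in\mathbb R^3$ and $\varepsilon>0$. There is a vector field $w\in C_c^\infty(\{|x-x_0|<\varepsilon\})$ with*
$$\|w\|_{\dot B^{-1+3/p}_{p,q}}+\|w\|_{L^2}<\varepsilon$$
*such that the solution of (cNS) with datum $(\rho_0,u_0+w,\theta_0)$ has maximal time $T<\varepsilon$. Moreover, as $t\uparrow T$,*
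$$\rho(t,x_0)\sim C_1(T-t)^{-3(1-1/\beta)},\qquad\theta(t,x_0)\sim C_2(T-t)^{-2(1-1/\beta)},$$
*where $C_1,C_2>0$ and $\beta\in(5/4,3-\sqrt3)$ is the exponent of Proposition 2.1.*

**Remark.**

1. The theorem applies to $(\rho_0,u_0,\theta_0)=(1,0,0)$, the state perturbed in [1], and to every equilibrium of positive temperature. No smallness of the critical norm gives any lower bound on the lifespan. For $3<p<6$ this contrasts with the local well-posedness of the barotropic system.

2. By [6], the threshold $p=3$ cannot be lowered. For all pairs $(p,q)$ excluded from the theorem, $\dot B^{-1+3/p}_{p,q}\subset L^{3,\infty}$. The norm then controls the scale-invariant kinetic energy $r^{-1}\int_{B_r}|w|^2$, which rules out our mechanism. We make no claim about regularity for $p=3$, $q\le2$.

3. The specific heat is normalized to $1$ in [1]. We use the monatomic value $3/2$ in an essential way.

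The proof has three parts. Viscosity converts a fast oscillation of the velocity into any prescribed amount of heat. A uniform inviscid gas at rest, heated suitably, implodes without forming a shock. Finally, finitely many adjustments of the heating keep the viscous flow on the implosion.

The second part rests on a closed Riccati system for radial monatomic flows. Invariant regions for gradient variables are a classical tool (see [3]), and our variables are adapted to the projective symmetry of this gas (see [19]). Exchanging time and space is borrowed from control theory [15]. A Guderley shock is reached from classical data in [7], by different means. The scheme of the third part comes from [16,2,4,10]. We prove the version we need, which allows a cold far field and adjusts only the temperature.

## 2. Preliminary

We write $(\mathrm{cNS})_\nu$ for the system with $\mu,\lambda,\kappa$ multiplied by $\nu$. Thus $\nu=0$ gives the Euler equations. We set
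$$P=\rho\theta,\qquad c=\sqrt{5\theta/3},\qquad S=\log(P\rho^{-5/3}),\qquad \bar U=(1,0,3/5).$$
The *residual* of a triple $(\rho,u,\theta)$ is the error it leaves in the equations, solved for the time derivatives.

**Proposition 2.1** (Shao–Wang–Wei–Zhang [20, Theorem 1.1]). *There are $\beta\in(5/4,3-\sqrt3)$, $a_0\in(0,1)$ and smooth radial profiles $\mathsf U(|y|)y/|y|$ and $\mathsf C(|y|)$ with the following properties. With $\tau=1-t$ and $y=x/\tau^{1/\beta}$, the functions*
$$u=\beta^{-1}\tau^{1/\beta-1}\mathsf U\frac y{|y|},\qquad c=\beta^{-1}\tau^{1/\beta-1}\mathsf C,\qquad\rho=c^3\tag{2.1}$$
*solve the Euler equations, and*
$$\mathsf C\gtrsim\langle y\rangle^{1-\beta},\qquad|\partial_{|y|}^j(\mathsf U,\mathsf C)|\lesssim_j\langle y\rangle^{1-\beta-j},\qquad1+\min\{\mathsf U',\mathsf U/|y|\}-|\mathsf C'|\ge a_0.\tag{2.2}$$

One non-degeneracy condition in [20] is checked by computer. The properties (2.2) are preserved under $(\mathsf U,\mathsf C)\mapsto\alpha^{-1}(\mathsf U,\mathsf C)(\alpha\,\cdot)$, and we allow this rescaling.

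The next lemma is the standard $H^k$ energy estimate for hyperbolic–parabolic systems [13].

**Lemma 2.2.** *Let $k\ge4$ and $0<\nu\le1$. Let $U^*=(\rho^*,u^*,\theta^*)$ be smooth on $[0,T]\times\mathbb R^3$, with residual $f$. Suppose that $1/\rho^*$ and the space derivatives of $U^*$ of order at most $k+2$ are bounded by $C_*$. There is $C=C(k,C_*,\nu)$ such that, if a smooth datum $U_0$ satisfies*
$$e_0:=\|U_0-U^*(0)\|_{H^k}+\|f\|_{L^1(0,T;H^k)}\le e^{-2C(1+T)},$$
*then its solution $U$ of $(\mathrm{cNS})_\nu$ is smooth on $[0,T]$, and $\|U-U^*\|_{L^\infty H^k}\le e^{C(1+T)}e_0$. If also $1/\theta^*\le C_*$, then $C$ is independent of $\nu$.*

For fixed $\nu$, the pressure terms are absorbed by the viscosity. For positive temperature they cancel after symmetrization.

We also use the classical theory of quasilinear hyperbolic systems in one space dimension [15]. Propagation has finite speed. A smooth solution continues while it stays bounded in $C^1$ with values in a compact subset of the hyperbolic region. Data that are $C^1$-close to a constant solution give a solution that is $C^1$-close to it on any fixed compact region.

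## 3. Proof of Theorem 1.1

The following two propositions are proved in Appendices A and B.

**Proposition 3.1** (Implosion from rest at constant density). *There is a radial Euler solution $V$, smooth with positive density and temperature on $([0,1]\times\mathbb R^3)\setminus\{(1,0)\}$, such that:*

- *$V(0)=(1,0,\Theta)$ for some smooth $\Theta>0$;*
- *$V=\bar U$ for large $|x|$ and near $(t,x)=(0,0)$;*
- *$V$ is given by (2.1) near $(t,x)=(1,0)$.*

**Proposition 3.2** (Selection). *There are $k\ge4$, $t_0\in(0,1)$ and $b_1,\dots,b_{n_0}\in C_c^\infty$ with the following property. Let $W_i$ solve the Euler equations linearized at $V$, with datum $(0,0,b_i)$. Given $C_*$, for all small $\delta>0$ and $\nu=\delta^2$, there are $R_\delta,\varepsilon_\delta>0$ for which the following holds whenever $R\ge R_\delta$.*

*Let $F$ be smooth on $[0,1]\times\mathbb R^3$ and vanish for $|x|\le R$. Suppose that $\bar U+F$ satisfies the bounds of Lemma 2.2 with constant $C_*$, and has residual at most $\varepsilon_\delta$ in $L^\infty H^k$. Let*
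$$V(t_0)+F(t_0)+\sum_ia_iW_i(t_0)+E_{\mathbf a},\qquad|\mathbf a|\le2\delta,$$
*be a continuous family of smooth data with*
$$\|E_{\mathbf a}\|_{H^k}\le C_*\delta^2,\qquad\|E_{\mathbf a}\|_{H^k(|x|\ge R/2)}\le\varepsilon_\delta.$$
*Then, for some $\mathbf a$, the solution of $(\mathrm{cNS})_\nu$ with this datum at time $t_0$ is smooth on $[t_0,1)$. Its density and temperature at $x=0$ are asymptotic to those of $V$ as $t\uparrow1$.*

The third proposition converts velocity into heat.

**Proposition 3.3** (Heating). *Let $0<\nu\le1$ and $k\ge4$. Let $(\rho_0,u_0,\theta_0)$ be a smooth datum and let $h\in C_c^\infty$. Suppose that the solution $U$ of $(\mathrm{cNS})_\nu$ with datum $(\rho_0,u_0,\theta_0+h^2/3)$ is smooth on $[0,t_0]$. Then there are real vector fields*
$$w_N=h\,(\cos Nx_3,\sin Nx_3,0)+\sum_{j\ge1,\ n\ne0}N^{-j}w_{j,n}(x)e^{inNx_3}\tag{3.1}$$
*with the following properties. The sum is finite, and each $w_{j,n}$ is smooth and supported in $\operatorname{supp}h$. For large $N$, the solution $U_N$ with datum $(\rho_0,u_0+w_N,\theta_0)$ is smooth on $[0,t_0]$, and $U_N(t_0)-U(t_0)\to0$ in $H^k$.*

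*If the data and $h$ depend continuously on a parameter in a compact set, then so does $w_N$, and the convergence is uniform.*

**Proof.** Put $s=N^2t$, $\zeta=Nx_3$ and $\mathsf D=e_3\partial_\zeta+N^{-1}\nabla_x$. For functions of $(s,x,\zeta)$ the equations become

$$
\begin{aligned}
\partial_s\rho&=-N^{-1}\mathsf D\cdot(\rho u),\\
\rho\,\partial_su&=\nu\mathcal L(\mathsf D)u-N^{-1}\big(\rho u\cdot\mathsf Du+\mathsf D(\rho\theta)\big),\\
\tfrac32\rho\,\partial_s\theta&=\nu\kappa\mathsf D^2\theta+\nu\Phi(\mathsf Du)-N^{-1}\big(\tfrac32\rho u\cdot\mathsf D\theta+\rho\theta\,\mathsf D\cdot u\big).
\end{aligned}
$$

We seek an expansion $\sum_jN^{-j}(\rho^j,u^j,\theta^j)$. The leading terms are $\rho^0=\rho_0$ and
$$u^0=u_0+he^{-\nu\mu s/\rho_0}(\cos\zeta,\sin\zeta,0),\qquad\theta^0=\theta_0+\frac{h^2}3\big(1-e^{-2\nu\mu s/\rho_0}\big).$$

Let $b_0=\nu\min\{\mu,2\kappa/3\}/\sup\rho_0$. Let $\mathcal P$ consist of sums of two kinds of functions:

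- polynomials in $s$, independent of $\zeta$, with coefficients in $H^\infty_x$;
- trigonometric polynomials in $\zeta$, supported in $\operatorname{supp}h$, that are $O(e^{-bs})$ with all derivatives for every $b<b_0$.

We construct the terms with $j\ge1$ in $\mathcal P$, with $\rho^j=\theta^j=0$ at $s=0$. Since $u_3^0$ is independent of $\zeta$, we have $\rho^1=0$.

Suppose $\rho^j$ and all terms of lower order are known. Then $u^j$ solves
$$\rho_0\partial_su^j-\nu\operatorname{diag}(\mu,\mu,2\mu+\lambda)\partial_\zeta^2u^j\in\mathcal P.$$
Solving mode by mode in $\zeta$ gives $u^j\in\mathcal P$ for any initial value $\sum_{n\ne0}\alpha_n(x)e^{in\zeta}e_3$ that is a finite sum supported in $\operatorname{supp}h$. The next density term satisfies
$$\partial_s\rho^{j+1}+\rho_0\partial_\zeta u_3^j\in\mathcal P,$$
with a known right side. The coefficient $\alpha_n$ contributes $i\rho_0^2\alpha_n/(n\nu(2\mu+\lambda))$ to the $n$-th mode of $\int_0^\infty\rho_0\partial_\zeta u_3^j\,ds$. We can therefore choose the $\alpha_n$ so that every nonzero mode of $\rho^{j+1}$ tends to zero as $s\to\infty$. Then $\rho^{j+1}\in\mathcal P$. Finally, $\theta^j\in\mathcal P$ is obtained from its heat equation in $\zeta$.

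Truncate at order $J$ and define $w_N$ by the initial velocity. Let $s_*=K_0\log N$, where $K_0b_0>k+1$. At $s=s_*$, the decaying parts tend to zero in $H^k(dx)$. The polynomial parts with $j\ge1$ are $O(N^{-1}\log^CN)$. Hence the approximate solution at that time tends to $U(0)$ in $H^k$.

In the variables $(s,Nx)$, the triple $(\rho,u/N,\theta/N^2)$ solves the same system $(\mathrm{cNS})_\nu$. For large $N$, the approximate solution satisfies the bounds of Lemma 2.2 on $[0,s_*]$ with a constant independent of $J$. Its residual is $O(N^{2-J})$. The error at $s_*$, measured in the original $H^k$ norm, is therefore $O(N^{CK_0+k+4-J})$. We take $J$ large.

A second application of Lemma 2.2, on $[s_*/N^2,t_0]$ with $U^*=U$, completes the proof. Each step is continuous and uniform in a compact parameter. $\square$

**Proof of Theorem 1.1.** Assume $x_0=0$ and put $\bar\rho=\rho_0(0)$. For $L>0$, the functions
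$$\big(\bar\rho^{-1}\rho,\ \nu\bar\rho Lu,\ (\nu\bar\rho L)^2\theta\big)(\nu\bar\rho L^2t,\,Lx)\tag{3.2}$$
solve $(\mathrm{cNS})_\nu$. Let $(\tilde\rho_0,\tilde u_0,\tilde\theta_0)$ be the rescaled datum. It tends to $(1,0,0)$ in $C^\infty_{\rm loc}$ as $L\to0$. Regarded as a time-independent triple, it has residual $O(L^{1/2})$ in $H^k$.

We choose in turn $\delta$ (with $\nu=\delta^2$), $R$, an integer $K$, $L$, and finally the frequencies.

*Step 1: a uniformly hot gas.* The triple $V+\sum a_iW_i$ has residual $O(\delta^2)$ on $[0,t_0]$. By Lemma 2.2, the solution $U_{\mathbf a}$ with datum $(1,0,\Theta+\sum a_ib_i)$ satisfies
$$U_{\mathbf a}=V+\sum_ia_iW_i+O(\delta^2)\quad\text{in }L^\infty(0,t_0;H^{k+4}).\tag{3.3}$$
Fix $\delta$ small enough for Proposition 3.2. The constant $C_*$ there will depend only on (3.3) and on the given datum.

*Step 2: localization of the heat.* Let $\chi$ be a cutoff with values in $[0,1]$, equal to $1$ on $|x|\le1$ and supported in $|x|\le2$. Put $\chi_R=\chi(\cdot/R)$, $\Theta_R=\frac35\chi_R^2$, and
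$$F=(1-\chi_R)(\tilde\rho_0-1,\tilde u_0,\tilde\theta_0)+\big(0,\,-t\nabla\Theta_R,\,\Theta_R-\tfrac35\big).$$
The residual of $(1,-t\nabla\Theta_R,\Theta_R)$ is $O(R^{-2})$ on a set of volume $O(R^3)$. Thus the residual of $\bar U+F$ in $H^k$ is $O(R^{-1/2})+o(1)$ as $L\to0$.

The residual of $U_{\mathbf a}+F$ contains in addition only terms bounded by $C\|U_{\mathbf a}-\bar U\|_{H^{k+2}(|x|\ge R)}$. These tend to zero as $R\to\infty$, uniformly in $\mathbf a$. Set
$$h_{\mathbf a}=\chi_R\sqrt{3\big(\Theta+\textstyle\sum a_ib_i\big)}.$$
For large $R$, the datum
$$(\tilde\rho_0,\ \tilde u_0,\ \tilde\theta_0+h_{\mathbf a}^2/3)\tag{3.4}$$
differs from $(U_{\mathbf a}+F)(0)$ by $\chi_R(\tilde\rho_0-1,\tilde u_0,\tilde\theta_0)$, which tends to zero with $L$.

Apply Lemma 2.2 with $\nu$ fixed. For $R$ large and then $L$ small, the solutions with data (3.4) satisfy the hypotheses of Proposition 3.2 at time $t_0$, with strict inequalities.

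*Step 3: replacement of heat by velocity.* Apply Proposition 3.3 successively $K$ times, each time with amplitude $h_{\mathbf a}/\sqrt K$ and with frequencies $N_1\ll\dots\ll N_K$. This gives a continuous family of data
$$(\tilde\rho_0,\ \tilde u_0+\tilde w_{\mathbf a},\ \tilde\theta_0)$$
whose solutions still satisfy the hypotheses of Proposition 3.2. One of them implodes at $(t,x)=(1,0)$.

Consider the Littlewood–Paley blocks of the principal term in (3.1). Those with $2^j\simeq N$ are bounded in $L^p$ by $C\|h\|_{L^p}$. The other blocks and the correction terms contribute $o(1)$ to the critical norm. Hence $\tilde w_{\mathbf a}\to0$ in $\dot B^{-1+3/p}_{p,1}$ for $p>3$, and
$$\|\tilde w_{\mathbf a}\|_{\dot B^0_{3,q}}\le CK^{\frac1q-\frac12}\|h_{\mathbf a}\|_{L^3}+o(1),\qquad\|\tilde w_{\mathbf a}\|_{L^2}\le K^{\frac12}\|h_{\mathbf a}\|_{L^2}+o(1).$$

Undoing (3.2) multiplies the critical norm by at most $C(\nu\bar\rho)^{-1}$, and the $L^2$ norm by $(\nu\bar\rho)^{-1}L^{1/2}$. The support lies in $|x|\le2RL$, and the blow-up time is $\nu\bar\rho L^2$. Since $h_{\mathbf a}$ does not depend on $K$ or $L$, we may take $K$ large and then $L$ small. The asymptotics follow from (2.1). $\square$

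## Appendix A. Proof of Proposition 3.1

In this appendix, $t$ is the time remaining before the collapse, and the sign of the velocity is reversed. Thus (2.1) is an expanding flow for $t>0$. By (2.2), it extends smoothly to $t=0$, $r>0$.

Until Section A.6 the flow is radial and isentropic, with $\rho=c^3$:
$$c_t+uc_r+\frac c3\Big(u_r+\frac{2u}r\Big)=0,\qquad u_t+uu_r+3cc_r=0.\tag{A.1}$$
We use the mass coordinate $m=\int_0^r\rho r^2dr$.

### A.1. Characteristic identities

Define
$$X=\frac r{3c}\Big(3c_r+u_r-\frac ur\Big),\qquad Y=\frac r{3c}\Big(3c_r-u_r+\frac ur\Big),$$
$$M=\frac uc,\qquad z=\frac1c\Big(\frac r{t+\epsilon}-u\Big)-1,$$
where $\epsilon=0$ until further notice. Set
$$\mathcal D_\pm=\pm\frac rc\big(\partial_t+(u\pm c)\partial_r\big).$$
Both operators point towards increasing mass. We call their integral curves the $\pm$ characteristics, so $\mathcal D_-$ runs backward in $t$.

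**Lemma A.1.** *Smooth solutions of (A.1) satisfy*
$$
\begin{aligned}
\mathcal D_+X&=2(Y-X^2),&\mathcal D_-Y&=2(X-Y^2),\\
\mathcal D_+\log c&=Y-M,&\mathcal D_-\log c&=X+M,\\
\mathcal D_+M&=-2M+(M-Y)(3+M),&\mathcal D_-M&=M(1-M)+X(3-M),\\
\mathcal D_+z&=-z(z+1)+Y(2-z),&\mathcal D_-z&=(z+1)(z+2)-X(z+4).
\end{aligned}
$$

**Proof.** Put $\partial_+=\partial_t+(u+c)\partial_r$ and $D=u/r$, and let
$$A=u_r+3c_r=D+3cX/r,\qquad B=u_r-3c_r=D-3cY/r.$$
From (A.1),
$$\partial_+u=cB,\qquad\partial_+c=-\frac c3(B+2D),\qquad\partial_+D=\frac cr(B-D)-D^2,$$
$$\partial_+A=-\frac23A^2-\frac13AB-\frac13(A-B)D-\frac cr(A+B-2D).$$
Substitution gives the left column. The symmetry $(t,u,\epsilon)\mapsto(-t,-u,-\epsilon)$ gives the right column. $\square$

By (2.2), the function $|y|+\mathsf U-\mathsf C$ has exactly one zero. It defines a $+$ characteristic $\Gamma_0$ of the self-similar flow, issuing from the origin. We call $\Gamma_0$ the *cone*.

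### A.2. Prescribing the flow on the axis

For the self-similar flow, $1/c(t,0)$ is a multiple of $t^{1-1/\beta}$. Choose a smooth, concave, nondecreasing function $\omega$ that equals this multiple for $t\le t_a$ and equals $1$ for $t\ge t_b$. We construct a smooth solution near $r=0$ with $c(t,0)=1/\omega(t)$ by the usual Fuchsian argument (compare [18]).

Insert $c=\sum c_j(t)r^{2j}$ and $u=\sum u_j(t)r^{2j+1}$ in (A.1). Starting from $c_0=1/\omega$, the first equation determines $u_j$ and the second determines $c_{j+1}$. Borel's lemma gives an approximate solution whose error vanishes to infinite order at $r=0$. We may take it to be the self-similar flow for small $t$ and the constant state for large $t$.

Near the axis, (A.1) is symmetric hyperbolic with $r$ as the evolution variable. Its zero-order term is $O(1/r)$. Solve outward from $r=r_0$ with the data of the approximate solution. As long as the $H^2(\mathbb R_t)$ norm of the difference is at most $r$, its $H^j$ norm satisfies
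$$e_j'\le C_je_j/r+C_{j,n}r^n\qquad\text{for every }n.$$
Taking $n>C_j$ gives $e_j\le Cr^{n+1}$, on an interval of $r$ independent of $j$ and $r_0$. Letting $r_0\to0$ gives an exact solution that differs from the approximate one by a flat function. It is therefore smooth across the axis. By finite propagation speed, it is still self-similar for small $t$ and constant for large $t$.

Joining it to the self-similar flow gives a solution on a tube $m\le m_0$, for all $t>0$. For small $m_0$, the path $m=m_0$ crosses $\Gamma_0$ at a time $t_c$ in the self-similar part, and lies inside the cone afterwards.

### A.3. The interior of the cone

We solve outward from $m=m_0$, $t\ge t_c$, with $m$ as the evolution variable. In mass coordinates the system is hyperbolic in this direction. The domain of determinacy is bounded by the continuation of $\Gamma_0$.

**Lemma A.2.** *This solution exists for all $m$. Inside the cone and on it,*
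$$0\le X\le1,\qquad0\le Y<1,\qquad Y\le M\le\sqrt3,\qquad c\ge1.\tag{A.2}$$
*On $\Gamma_0$ we have $X>0$ and $z>0$. Moreover, $X$, $Y$, $M$ and $c-1$ tend to zero uniformly in the cone as $t\to\infty$.*

**Proof.** Every interior point is joined to the axis by both characteristics. On the axis,
$$X/r^2=Y/r^2=-\omega\omega''/3\ge0,\qquad M/r=\omega'\ge0.$$
Near the axis, $\hat X=X/r^2$ and $\hat Y=Y/r^2$ satisfy
$$\mathcal D_+\hat X=2(\hat Y-\hat X)+O(r)\hat X,\qquad\mathcal D_-\hat Y=2(\hat X-\hat Y)+O(r)\hat Y.$$
For large $C$, the function $e^{-Cr}\min\{\hat X,\hat Y\}$ therefore has no negative minimum on a small characteristic triangle based on the axis. So $X,Y\ge0$ near the axis.

The square $[0,1]^2$ is invariant for the first row of Lemma A.1. The inequality $\mathcal D_-Y\le2(1-Y^2)$ then gives $Y<1$. Next,
$$\mathcal D_-(M/r)=X(3-M)/r,\qquad\mathcal D_-M\le3-M^2\quad(M\le3),$$
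which gives $0\le M\le\sqrt3$. Along a $-$ characteristic, $M$ is nondecreasing while $M\le1$, and it cannot return below $1$. Since
$$\mathcal D_-(M-Y)=(M+X)(1-M)+2Y^2,$$
we get $Y\le M$. Hence $c$ is nonincreasing along $\mathcal D_+$ and nondecreasing along $\mathcal D_-$. This proves (A.2) and bounds $c$ from above for $m\ge m_0$.

These estimates give $C^1$ bounds on bounded intervals of $m$, so the solution is global. It equals the constant state in a region $r\le t-t_d$.

In the self-similar part, $Y>0$ near the axis. Since $\mathcal D_-Y\ge-2Y^2$, also $Y>0$ on the cone. There $X$ is constant, so $X=\sqrt Y>0$. Also $z>0$ there, because $u+c=r/(\beta t)<r/t$. Both signs persist along $\Gamma_0$ by Lemma A.1.

Parametrize $\Gamma_0$ by $\int c\,dt/r$. This parameter tends to infinity. The bound $c\ge1$ shows that $M-Y$ is integrable, and the equation for $\mathcal D_+M$ gives $M\to0$ on $\Gamma_0$.

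By monotonicity along $\mathcal D_-$, we get $M\to0$ throughout the cone, and hence $Y\to0$. For $M\le1/2$ we have $\mathcal D_-\log c\le2\mathcal D_-M$, so $c\to1$. Finally, $r\simeq t$ wherever the flow is not constant, and $\mathcal D_+X=2(Y-X^2)$ gives $X\to0$. $\square$

### A.4. Barriers outside the cone

For $z>0$, put
$$\phi_1=\frac{2z}{z+6},\qquad\phi=\max\Big\{\phi_1,\frac z6\Big\},\qquad\psi=\max\Big\{1,\sqrt{2z/5}\Big\}.$$
Lemma A.1 gives three identities.

**(a)** Where $Y=-\phi_1$,
$$(z+6)^2\,\mathcal D_-(Y+\phi_1)=X(2z^2+12z+24)+4z^2+36z+24.$$
This is positive if $X\ge-1$, or if $X\ge-2$ and $z>2$.

**(b)** Where $Y=-z/6$,
$$\mathcal D_-\Big(Y+\frac z6\Big)=\frac{X(8-z)}6+\frac{(z+1)(z+2)}6-\frac{z^2}{18}.$$
This is positive if $z\ge6$ and $|X|\le2z/5$.

**(c)** Where $X=2z/5$,
$$\mathcal D_+\Big(X-\frac{2z}5\Big)=\frac25\Big(\frac{z(z+5)}5+Y(z+3)\Big).$$
This is positive if $Y\ge-\phi$.

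**Lemma A.3.** *Outside its cone, the self-similar flow satisfies $z>0$ and $-\phi_1<Y<1$.*

**Proof.** In this region $u+c<r/(\beta t)$, so $z>0$. The quantities $X,Y,z$ depend only on $|y|$. Both $-\mathcal D_+$ and $\mathcal D_-$ act on them as positive multiples of $\partial_{|y|}$. The stated inequalities hold on the cone, where also $X>0$.

As long as $Y\le1$, the inequality $-\mathcal D_+X\ge2(X^2-1)$ keeps $X>-1$. Then (a) keeps $Y>-\phi_1$.

Suppose $Y$ first reaches $1$. At that point $X\ge1$. The equilibrium $(1,1)$ cannot be reached, so $X>1$. The set $\{1\le Y\le X\}$ is invariant as $|y|$ increases. Hence $2rc_r/c=X+Y\ge2$ from then on, contradicting the decay of $\mathsf C$. $\square$

### A.5. Completion of the isentropic flow

Fix a large time $t_1$. We use the following observation twice. Consider a strip along a compact arc of a $+$ characteristic on which the solution is known, with width $\delta$ at one end. While $X,Y$ stay bounded, the width remains $O(\delta)$. Thus $u$ and $c$ differ from their values on the arc by $O(\delta)$. So does $Y$, which is transported across the strip. Consequently, $X$ solves a Riccati equation whose coefficients are within $O(\delta)$ of those on the arc.

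First enlarge the data on $m=m_0$ to $t\ge t_c-\delta$. By the observation and a continuity argument, the solution extends to a $+$ characteristic $\Gamma$ slightly outside $\Gamma_0$, up to time $t_1$. Continue $\Gamma$ backward through the self-similar flow. It reaches $t=0$ at a positive radius.

By Lemmas A.2 and A.3, for small $\delta$ we have $X>0$ at the end $t=t_1$, and
$$z>0,\qquad-\phi<Y<1\quad\text{on }\Gamma.\tag{A.3}$$
Near $t=0$, the function $Y$ is bounded on $\Gamma$ while $z\to\infty$. Hence (A.3) remains true on $0\le t\le t_1$ for a small $\epsilon>0$ in the definition of $z$. Fix such an $\epsilon$.

We now extend the data at $t=t_1$ beyond $\Gamma$. Extend $X,Y$ smoothly. Cut $X$ off to zero over an interval of length $\delta'$, and then cut $Y$ off over the next such interval. Recover $u,c$ from
$$c_r=\frac c{2r}(X+Y),\qquad\Big(\frac ur\Big)_r=\frac{3c}{2r^2}(X-Y).\tag{A.4}$$
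Beyond these intervals, $c$ and $u/r$ are constant, and $t_1u/r$ is small.

Solve backward in $t$ from these data. To the left of $\Gamma$ we recover the known solution. For large $r$ the solution is the explicit flow with uniform density and linear velocity.

Let $\Gamma'$ be the $+$ characteristic through the outer end of the first interval. Between $\Gamma$ and $\Gamma'$, the terminal values satisfy $0\le X\le X|_\Gamma+O(\delta')$. Riccati comparison gives $X\le X|_\Gamma+O(\delta')$ at all earlier times. A lower bound follows from $-\mathcal D_+X\ge-2Y$. The observation therefore applies for small $\delta'$, and (A.3) holds on $\Gamma'$.

We claim that, on and to the right of $\Gamma'$,
$$z>0,\qquad-\psi<X<\frac{2z}5,\qquad-\phi<Y<\psi.\tag{A.5}$$
These inequalities hold at $t=t_1$. Going backward in time, $+$ characteristics start on that slice, and $-$ characteristics start there or on $\Gamma'$. We check that no inequality can be the first to fail.

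- Since $X\le2z/5$, we have $\mathcal D_-z>0$.
- The lower bound for $Y$ is preserved by (a) and (b).
- The upper bound for $X$ is preserved by (c).
- Since $X\le\psi^2$, we have $\mathcal D_-(Y-\psi)\le2(\psi^2-Y^2)$. This preserves $Y<\psi$.
- Where $\psi$ is not constant, $z\ge5/2$ and $-\mathcal D_+z>0$. Hence $-\mathcal D_+(X+\psi)\ge2(X^2-\psi^2)$, which preserves $X>-\psi$.

This proves (A.5). Put $Q=(t+\epsilon)^{-1}-u/r=c(1+z)/r$. By (A.4) and (A.5),
$$|c_r|+|rQ_r|\le CQ.$$
Integrating in $r$ from $\Gamma'$ bounds $u$, $c$ and their derivatives on bounded sets. The continuity equation then bounds $c$ from below.

The solution is therefore smooth on $0\le t\le t_1$, except at $(0,0)$, and it is self-similar near that point.

### A.6. Constant initial density

Rescale $(t,r)$ by $t_1$. By Lemma A.2 and (A.4), the data at $t=1$ are within $\varepsilon_1$ of the constant state in $C^1(r\le3)$. Here $\varepsilon_1\to0$ as $t_1\to\infty$. The flow is constant for $r\le t-o(1)$.

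Let $m=m_1$ be the particle at $r=3/4$ when $t=1$. In the domain of dependence of its path, the flow is nonconstant only where $r\ge1/3$. The one-dimensional theory therefore gives
$$\|(u,P-3/5)\|_{C^1([0,1])}\le C\varepsilon_1\quad\text{on }m=m_1.$$
These data vanish near $t=1$. Extend them to smooth periodic functions of $t$, with $u$ odd and $P$ even about $t=1$, and with the same bound. Extend $r$ by $r_t=u$.

We discard the flow for $m>m_1$ and solve instead
$$r_m=\frac1{\rho r^2},\qquad P_m=-\frac{u_t}{r^2},\qquad u_m=-\frac{3P_t}{5\rho Pr^2}-\frac{2u}{\rho r^3},\qquad\rho=\Big(\frac{P(m,t)}{P(m,1)}\Big)^{3/5}.\tag{A.6}$$
The identity $r_t=u$ propagates in $m$. Thus (A.6) is the radial Euler system, with the entropy of each particle chosen so that $\rho(m,1)=1$.

The trace $P(m,1)$ is a bounded functional on $H^1_t$, so the usual iteration gives local smooth solutions. By uniqueness they keep the parity, and hence $u(m,1)=0$. Near $m=m_1$ we have $P(m,1)=3/5$, so the two flows join smoothly.

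The variables $R_\pm=P_t\pm\rho c\,u_t$ satisfy
$$\Big|\Big(\partial_m\pm\frac1{\rho cr^2}\partial_t\Big)R_\pm\Big|+|u_m|+|P_m|\le C(|u|+|R_+|+|R_-|)$$
as long as the solution is close to the constant state in $C^1$. The nonlocal coefficient causes no loss, because $\partial_mP(m,1)=-u_t(m,1)/r^2$. For small $\varepsilon_1$, Gronwall's inequality gives existence up to $r=10$, with $C^1$ distance $O(\varepsilon_1)$ from the constant state.

Finally, cut off $P(\cdot,1)-3/5$ between $r=7$ and $r=8$, and solve backward from $t=1$. On $r\ge5$ this is a small one-dimensional problem, whose solution is smooth up to $t=0$. It agrees with the preceding flow for $5\le r\le11/2$.

Joining the two flows and reversing time gives $V$. $\square$

## Appendix B. Proof of Proposition 3.2

We return to the original time. Put $\tau=1-t$, $s=-\beta^{-1}\log\tau$ and $\beta_0=4\beta-5>0$. The time $t_0$ will be taken close to $1$, independently of $\delta$. Write $V=(\rho_V,u_V,\sigma^2)$ and $c=\sqrt{5/3}\,\sigma$.

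### B.1. Weighted energy estimate

Define
$$e=(\tau^{2/\beta}+|x|^2)^{\beta/2},\qquad d=\frac e{1+e},\qquad\ell=(A_1\tau+d)^{1/\beta}.$$
Then $-1\le\partial_td\le0$, $\sigma\simeq d^{1/\beta-1}$, $\rho_V\simeq\sigma^3$ and $|u_V|\le C\sigma$. Each space derivative costs a factor $d^{-1/\beta}$. By (2.2), for small $\tau$,
$$\Lambda:=|\nabla c|-\min\{\partial_ru_V,u_V/r\}\le\min\Big\{\frac{1-a_0}{\beta\tau},\frac Cd\Big\}.$$
Consequently, with $C$ independent of $A_1$,
$$\ell^\beta\big(\partial_t\log\ell+(|u_V|+c)|\nabla\log\ell|+\Lambda\big)\le-\frac{a_0A_1}\beta+C.\tag{B.1}$$
Fix $A_1$ so that the right side is at most $-1$.

Let $(\rho_*,u_*,\theta_*)=V+F$, and define $W=(\varrho,v,\vartheta)$ by
$$\rho=\rho_*e^\varrho,\qquad u=u_*+\sigma v,\qquad\theta=\theta_*+\sigma^2\vartheta.$$
With $D_t=\partial_t+u\cdot\nabla$, the equations in $|x|\le R$ are
$$
\begin{pmatrix}
D_t\varrho+\sigma\operatorname{div}v\\
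D_tv+\sigma\big((1+\vartheta)\nabla\varrho+\nabla\vartheta\big)-\nu\rho^{-1}\mathcal Lv\\
\frac32D_t\vartheta+\sigma(1+\vartheta)\operatorname{div}v-\nu\kappa\rho^{-1}\Delta\vartheta
\end{pmatrix}
=\ell^{-\beta}G_1(W)+\nu\ell^{\beta_0-\beta}\big(G_0+G_2(W,\ell\nabla v,\ell\nabla\vartheta)\big).\tag{B.2}
$$
The $G_i$ are smooth and remain bounded under repeated application of $\ell\nabla_x$. We have $G_1(0)=G_2(0)=0$, and $G_0$ has fixed compact support. The exponent $\beta_0$ comes from $\rho_V^{-1}\ell^{-2}\simeq\ell^{\beta_0-\beta}$.

In $|x|\ge R$, the factors $1+\vartheta$ are replaced by $\theta_*/\sigma^2+\vartheta$. There are also bounded lower-order terms and the residual of $\bar U+F$.

We measure derivatives of $W$ with the symmetrizer $H=\operatorname{diag}(1+\vartheta,I,\frac3{2(1+\vartheta)})$. Let $\chi_1\ge0$ be smooth, equal to $0$ on $|x|\le1/2$ and to $1$ on $|x|\ge3/4$. Set
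$$\Omega=\exp\big(K_\nu\tau\chi_1(x/R)\big),$$
where $K_\nu$ is a large multiple of $1/\nu$. We choose $R_\delta\ge K_\nu/\nu$, large enough to contain all fixed supports in $|x|<R_\delta/2$, and $\varepsilon_\delta=\nu e^{-K_\nu}$.

For $0<\eta\le1$, put
$$I_j=\int\Omega\,\ell^{2j-3-2\eta}|\nabla^jW|_H^2\,dx,\qquad J_j=\int\Omega\,\ell^{2j-3-2\eta-\beta}|\nabla^jW|_H^2\,dx.$$
Sobolev and interpolation inequalities on balls of radius comparable to $\ell$ give
$$|\ell^j\nabla^jW|\le C\ell^\eta(I_0+I_k)^{1/2}\quad(j\le k-2),\qquad J_j\le\epsilon J_k+C_\epsilon J_0\quad(j<k).\tag{B.3}$$

**Lemma B.1.** *There are an integer $k_0\ge4$ and a ball $B=\{|y|\le R_1\}$, larger than the sonic ball, with the following property. Let $k\ge k_0$ and $0<\eta<\beta_0$. There is an energy $\mathcal E\simeq I_0+I_k$ such that, while $\mathcal E+\nu$ is small,*
$$\frac{d\mathcal E}{ds}\le Ce^{2\eta s}\|W\|^2_{L^2(B,dy)}+C\nu^2e^{-2(\beta_0-\eta)s}.\tag{B.4}$$

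**Proof.** Consider first the Euler equations linearized at $V$, with $\Omega=1$. Apply $\nabla^k$ and put $W'=\nabla^{k-1}W$ and $\pi'=\varrho'+\vartheta'$. The commutators of top order are $k$ times
$$\partial_i(u_V)_j\,\langle\partial_iW',\partial_jW'\rangle_H+\partial_i\sigma\,(\partial_i\pi'\operatorname{div}v'+\partial_iv'\cdot\nabla\pi').$$
After integration by parts, $\partial_i\pi'\operatorname{div}v'$ may be replaced by $\partial_iv'\cdot\nabla\pi'$, up to lower-order terms. Since
$$2|\nabla\sigma||\nabla v'||\nabla\pi'|\le|\nabla c|\,|\nabla W'|_H^2,$$
the resulting expression is at least $-\Lambda|\nabla^kW|_H^2$. The energy flux is bounded by $(|u_V|+c)|\nabla^kW|_H^2$. Hence (B.1) gives
$$\frac{dI_k}{dt}\le-(2k-C)J_k+C_k\sum_{j<k}J_j,\tag{B.5}$$
where $C$ is independent of $k$ and $\eta\in(0,1]$. Choose $k_0$ with $2k_0-C\ge2$.

At order zero, insert the bounded factor $1+A_2\tau/d$ in $I_0$, and call the result $\tilde I_0$. Where $d\ge A_2\tau$, this factor is at most $2$. Its derivative along any characteristic is at most $-(A_2-C)/d$ there. All other terms have rate $O(1/d)$, with a constant independent of $A_2$. For large $A_2$ and small $\tau$, the remaining region lies in a fixed ball $B$. Thus
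$$\frac{d\tilde I_0}{dt}\le-J_0+C\tau^{-1-2\eta/\beta}\|W\|_{L^2(B)}^2.\tag{B.6}$$
Set $\mathcal E=I_k+C_k'\tilde I_0$, with $C_k'$ large. By (B.3), the linear estimate has a dissipative term $-(J_0+J_k)$.

We now estimate the remaining terms of the full system.

- The nonlinear first-order terms are symmetric with respect to $H$. By (B.3) and the Moser inequalities, they and the derivatives of $H$ contribute at most $C(\sqrt{\mathcal E}+\nu)(J_0+J_k)$.

- At top order, diffusion gives a negative multiple of
 $$\nu\int\Omega\,\ell^{2k-3-2\eta}\rho^{-1}|\nabla^{k+1}(v,\vartheta)|^2\,dx.$$
 This absorbs the derivatives of order $k+1$ in $G_2$ and in the viscous commutators. None of these terms contains $\nabla^{k+1}\varrho$. The remainder is at most $C\nu(J_0+J_k)$.

- The extra terms in $|x|\ge R$ contain $\nabla^{k+1}\varrho$ only when paired with $\nabla^kv$. Integrate by parts and use the viscous dissipation. These terms are then bounded by
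 $$\frac C\nu\int_{|x|\ge3R/4}\Omega\,(|W|^2+|\nabla^kW|^2)\,dx,$$
 which is absorbed by $\partial_t\Omega=-K_\nu\chi_1\Omega$. Space derivatives of $\Omega$ cost only $CK_\nu/R\le C\nu$.

- By Young's inequality, $G_0$ and the far-field residual contribute at most
 $$\tfrac14(J_0+J_k)+C\nu^2\tau^{-1+2(\beta_0-\eta)/\beta}.$$

Since $d/ds=\beta\tau\,d/dt$, this proves (B.4). $\square$

### B.2. The unstable space

Take $t_0$ so close to $1$ that $B$ lies in the self-similar region for $t\ge t_0$. All characteristics leave $B$. The linearized Euler equations therefore define a strongly continuous semigroup $e^{s\mathcal A}$ on $H^{k_0}(B)$.

Extend data from $B$ to $\mathbb R^3$ and use (B.5) with $k=k_0$ and $\eta=1$. The lower-order terms are bounded by the usual $H^{k_0-1}$ estimate. This gives
$$\|e^{s\mathcal A}W\|_{H^{k_0}(B)}\le Ce^{-s}\|W\|_{H^{k_0}(B)}+C_s\|W\|_{H^{k_0-1}(B)}.$$
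By compactness of the embedding, the essential growth bound is at most $-1$ [17]. Thus $\mathcal A$ has only finitely many spectral points with real part above $-1/2$, each of finite multiplicity [9, Section V.3].

Choose
$$0<\eta<\eta'<\min\{2\eta,\beta_0\}$$
so that no spectral point has real part $-\eta'$. There is an invariant splitting $H^{k_0}(B)=E_u\oplus E_s$, with $\dim E_u=n_0<\infty$. For some $\iota>0$ and a suitable inner product on $E_u$,
$$\|e^{s\mathcal A}|_{E_s}\|\le Ce^{-(\eta'+\iota)s},\qquad\langle\mathcal A\xi,\xi\rangle\ge-(\eta'-\iota)|\xi|^2\quad(\xi\in E_u).\tag{B.7}$$
Let $\Pi$ be the projection onto $E_u$. Below, a dot denotes a linearized perturbation.

Every element of $E_u$ satisfies
$$\nabla\dot S=0,\qquad\operatorname{curl}\dot u=0.\tag{B.8}$$
Indeed, particles in similarity variables follow the field $y+\mathsf U\,y/|y|$. By (2.2), they converge exponentially to $0$ in backward time. The continuity equation gives $\mathsf U'(0)=1-\beta$. Hence the differential of the backward flow on $B$ is $O(e^{-(2-\beta)s})$.

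The entropy perturbation is transported, so its gradient decays at the rate $2-\beta>\eta'$. By (B.7), that gradient vanishes on $E_u$. The two-form $d(\dot u\cdot dx)$ is then transported as well. Passing to similarity variables multiplies it by $e^{(2-\beta)s}$, while transport contributes $e^{-2(2-\beta)s}$. It therefore also vanishes on $E_u$.

### B.3. Control by the initial temperature

**Lemma B.2.** *For $t_0$ close to $1$, every element of $E_u$ equals $\Pi W(t_0)$ for a linearized solution with datum $(0,0,b)$, where $b\in C_c^\infty$.*

**Proof.** Since $E_u$ has finite dimension, it suffices to attain a dense subspace of the perturbations on $B$ that satisfy (B.8). We may ignore the support of $b$, since it can be cut off outside the domain of dependence of $B$.

Differentiate the Euler symmetry $(\rho,\alpha u,\alpha^2\theta)(\alpha t,x)$ at $\alpha=1$. This gives a radial linearized solution with datum $(0,0,2\Theta)$ and with $\dot S=2$ on $B$.

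It remains to attain smooth perturbations with $\dot S=0$ and potential velocity. By density, we may assume that their angular dependence is a single spherical harmonic $\mathcal Y$ of degree $l$.

Extend such a perturbation from $B$, keeping these properties, and solve backward from $t_0$. In a fixed tube of particles around the axis, $V$ is isentropic. The perturbation remains isentropic and irrotational there.

Near $(t,x)=(0,0)$ the background is constant, with sound speed $1$. The velocity potential then has the classical form
$$\mathcal Y\,r^l(r^{-1}\partial_r)^l\frac{G(t+r)-G(t-r)}r.$$
Multiply $G$ by a cutoff that vanishes near $0$ and equals $1$ at slightly later times. On a thinner tube $m\le m_*$, we obtain a linearized solution that vanishes near $t=0$ and is unchanged at later times. The number $m_*$ depends only on $V$. We take $t_0$ close enough to $1$ that $B$ lies in this tube.

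Reflect $V$ and this solution across $t=0$, with the velocities odd. To extend the solution to $m>m_*$, write
$$\dot P=\pi\mathcal Y,\qquad\dot S=\varsigma\mathcal Y,\qquad\dot u=f\mathcal Ye_r+g\nabla\mathcal Y,$$
with $\mathcal Y$ homogeneous of degree zero. In mass coordinates the linearized equations are
$$
\begin{aligned}
\varsigma_t&=-S_rf,\qquad g_t=-\pi/\rho,\\
f_t+r^2\pi_m&=-u_rf+\frac{3P_r}{5\rho}\Big(\frac\pi P-\varsigma\Big),\\
\pi_t+\frac53P\Big(\rho r^2f_m+\frac{2f}r-\frac{l(l+1)g}{r^2}\Big)&=-P_rf-\frac53\pi\operatorname{div}u,
\end{aligned}
$$
where the coefficients are those of $V$.

Impose $g=0$ and $\varsigma=\pi/P$ at $t=0$. The first row then expresses $g,\varsigma$ through $\pi,f$ by integration in time. The other two rows form a linear strictly hyperbolic system with evolution variable $m$, whose nonlocal terms have order zero.

Extend its coefficients and its data on $m=m_*$ beyond $|t|\le t_0$, preserving parity and cutting off the zero-order terms. The nonlocal terms are bounded on $H^j(\mathbb R_t)$ for every $j\ge1$. The system therefore has a smooth solution for all $m\ge m_*$, which joins the solution in the tube.

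By uniqueness, $f$ is odd in $t$. Thus $\dot u(0)=0$. The condition $\varsigma=\pi/P$ says that $\dot\rho(0)=0$. The datum has the required form. $\square$

### B.4. Selection of the imploding solution

Put $k=k_0+2$. By Lemma B.2, choose the $b_i$ so that the $\Pi W_i(t_0)$ form an orthonormal basis of $E_u$. Let $s_0=s(t_0)$ and $\xi(s)=\Pi W(s)$. The hypotheses give
$$\xi(s_0)=\mathbf a+O(\delta^2),\qquad\mathcal E(s_0)\le C\delta^2.$$
Consider a solution on an interval where
$$|\xi(s)|\le\delta e^{-\eta'(s-s_0)}.\tag{B.9}$$

Suppose also that $\mathcal E\le C_1\delta^2$ on this interval. On $B$, equation (B.2) has the form $\partial_sW=\mathcal AW+\mathcal N$, where
$$\|\mathcal N\|_{H^{k_0}(B)}\le C\big(\mathcal Ee^{-2\eta s}+\nu e^{-\beta_0s}\big)\le C(C_1)\delta^2e^{-\eta's}.$$
Duhamel's formula, (B.7) and (B.9) give
$$\|W\|_{H^{k_0}(B)}\le\big(C\delta+C(C_1)\delta^2\big)e^{-\eta's}.$$
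Inserting this in (B.4) yields $\mathcal E\le C\delta^2+C(C_1)\delta^4$. For $C_1$ large and $\delta$ small, this improves the assumed bound. Hence the solution remains smooth, with $\mathcal E\le C_1\delta^2$, as long as (B.9) holds.

When equality holds in (B.9),
$$\frac d{ds}\big|e^{\eta'(s-s_0)}\xi\big|^2\ge2\iota\delta^2-C\delta^3>0.$$
Every exit from (B.9) is therefore transversal.

Suppose that every $\mathbf a$ exits at a finite time $s_{\mathbf a}$, where we set $s_{\mathbf a}=s_0$ if $|\xi(s_0)|\ge\delta$. By transversality and continuous dependence, the map
$$\mathbf a\longmapsto\frac{\xi(s_{\mathbf a})}{|\xi(s_{\mathbf a})|}$$
is continuous from the ball $|\mathbf a|\le2\delta$ to the unit sphere of $E_u$. On the boundary it equals $\mathbf a/|\mathbf a|+O(\delta)$. This contradicts Brouwer's theorem.

Thus (B.9) holds for all $s\ge s_0$ for some $\mathbf a$. That solution is smooth on $[t_0,1)$, and (B.3) gives $|W(t,0)|\le C\delta\tau^{\eta/\beta}\to0$. This proves Proposition 3.2. $\square$
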